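\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\SL{\operatorname{SL}}
\def\SO{\operatorname{SO}}
\def\SU{\operatorname{SU}}
\def\Ad{\operatorname{Ad}}

\begin{document}

\title[Strongly minimal manifolds with prescribed retracts]{Strongly minimal compact complex manifolds with prescribed retracts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite connected simplicial complex is shown to be a retract of a compact complex manifold whose proper complex-analytic subsets are all finite. These manifolds are strongly minimal with trivial geometry, and their dimension is bounded in terms of that of the complex. As a consequence, every finitely presented group is a retract of the fundamental group of such a manifold of one fixed dimension. For any prescribed $n$, the examples can also be given a free holomorphic action of $\SL_n(\CC)$.
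\end{abstract}

\maketitle

\section{Introduction and preliminaries}

A compact complex manifold of positive dimension is \emph{strongly minimal} if all its proper complex-analytic subsets are finite. The purpose of this paper is to show that this condition is compatible with arbitrarily complicated topology. We prove (Theorem~\ref{main}) that \emph{every finite connected simplicial complex is a retract of a strongly minimal compact complex manifold with trivial geometry}. The dimension needed depends only on the dimension of the complex. Thus, in one fixed dimension, every finitely presented group is a retract of the fundamental group of such a manifold, and there is a single example whose fundamental group contains all finitely presented groups. We also show that every complex linear group acts freely on some such manifold.

The terminology comes from model theory, where $X$ is viewed as a structure $\mathcal A(X)$ with a predicate for each complex-analytic subset of each $X^n$. A strongly minimal $X$ is a curve, a torus, or else has \emph{trivial geometry}, meaning that algebraic dependence in elementary extensions of $\mathcal A(X)$ is always witnessed by pairs. Moosa and Pillay~\cite{mp} single out the identification of the manifolds of this third kind as a central problem. They show that such an $X$ can be presented in a countable language exactly when it has countably many finite-to-finite self-correspondences, and is $\aleph_0$-categorical in such a language exactly when it has finitely many. Using an example of McMullen, they exhibit a trivial strongly minimal K3 surface with automorphism group $\ZZ$.

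For K\"ahler manifolds the expected answer is a short list. A strongly minimal K\"ahler manifold of dimension greater than one should be, up to a finite unramified cover, a torus or an irreducible hyperk\"ahler manifold; see~\cite{mpk, cdv}. This is proved in dimension three in~\cite{cdv} and in dimension four in~\cite{campana, vikash}. In arbitrary dimension, the recent preprint~\cite{abundance} gives the abundance theorem on which the conjecture rests, assuming logarithmic Iitaka subadditivity, and~\cite{abelianity} implies that the fundamental group is virtually abelian. We do not use these results.

The non-K\"ahler examples that we know of from the literature are the Inoue surfaces~\cite{inoue} and certain Oeljeklaus--Toma manifolds~\cite{ot, ov, ovv}, whose model theory is studied in~\cite{mmt, mt}. They are aspherical, with solvable fundamental group. To our knowledge no strongly minimal manifold of dimension greater than one was known whose fundamental group is not virtually solvable. Our theorem shows that these examples are not representative: a list of all the trivial strongly minimal manifolds of a given large dimension must involve every finitely presented group.

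If subvarieties are allowed, the analogous phenomenon is well known. Taubes~\cite{taubes} realised every finitely presented group as the fundamental group of a twistor space, and Kapovich~\cite{kapovich} realised it as a free factor for the twistor space of a conformally flat $4$-manifold. Twistor spaces are covered by rational curves. We start from twistor spaces too, and our work lies in getting rid of every subvariety.

There are three steps. In Section~\ref{deform} we give a criterion for the product of a manifold $Y$ with a torus to carry a strongly minimal complex structure. It asks that $Y$ have commuting vector fields with no invariant subvarieties, and an abelian covering with no compact subvarieties; $Y$ itself may have many subvarieties. The deformation used is akin to the suspensions in~\cite{amn} and to the deformations of Ghys~\cite{ghys}. The device of working with a subvariety of least dimension is used in~\cite{ovv}. In Sections~\ref{warmup} and~\ref{general} we verify the criterion, first for quotients of semisimple groups, and then for bundles over manifolds locally modelled on flag varieties. The key point there is to conjugate the complex structure along a foliation, which turns the fibres of the bundle into real submanifolds that are Zariski dense. In Section~\ref{retracts} we supply a conformally flat manifold with the required retract. The use of arithmetic groups to go beyond dimension four was suggested by Kapovich~\cite{kapovich}, in analogy with~\cite{cd}, and the congruence argument is of the kind used by Millson~\cite{millson}.

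\smallskip

Manifolds are connected unless they arise as covering spaces. A \emph{subvariety} is an irreducible closed complex-analytic subset. The only model theory needed is the following.

\begin{fact}[{\cite[Proposition~5.1]{ps}}]
\label{trichotomy}
A strongly minimal compact complex manifold is a projective curve, or a complex torus, or has trivial geometry.
\end{fact}

We will also use two standard lemmas.

\begin{lemma}
\label{sections}
Suppose $S$ is a complex manifold with no nonconstant meromorphic functions, $\mathcal F$ is a coherent sheaf of rank $r$ on $S$, and $V\to H^0(S,\mathcal F)$ is a linear map. Then the elements of $V$ whose image vanishes on a dense open set form a subspace of codimension at most $r$.
\end{lemma}

\begin{proof}
Take a maximal tuple $s_1,\dots,s_p$ in the image that is linearly independent at a general point of $S$. Then $p\leq r$. Any section in the image agrees on a dense open set with some $\sum\phi_is_i$. By Cramer's rule the $\phi_i$ are meromorphic on $S$, and so they are constant.
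\end{proof}

A real submanifold $C$ of a complex manifold $(Y,J)$ is \emph{generic} at $y\in C$ if $T_yC+JT_yC=T_yY$. This is an open condition on $y$.

\begin{lemma}
\label{generic}
If $C$ is generic at some point, then the only complex-analytic subset of $Y$ containing $C$ is $Y$.
\end{lemma}

\begin{proof}
Work in a chart in which $C$ is everywhere generic. If a holomorphic function vanishes on $C$, then by complex linearity so do its first partial derivatives. By induction all its derivatives vanish on $C$. So a complex-analytic set containing $C$ has nonempty interior, and $Y$ is connected.
\end{proof}

\section{Removing subvarieties by deformation}
\label{deform}

\begin{definition}
\label{admissible}
An \emph{admissible manifold} is a compact complex manifold $Y$, together with a holomorphic action of a vector group $U=\CC^k$ and a smooth $U$-invariant map $\eta:Y\to\RR^b/\ZZ^b$, such that
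\begin{itemize}
\item[(1)] the only $U$-invariant complex-analytic subsets of $Y$ are $\emptyset$ and $Y$, and
\item[(2)] the covering space
$$\widehat Y:=\{(y,t)\in Y\times\RR^b:\eta(y)=t+\ZZ^b\}$$
has no compact subvarieties of positive dimension.
\end{itemize}
\end{definition}

The group $U$ acts on $\widehat Y$ through $y$, and $\ZZ^b$ acts through $t$. These actions are holomorphic and commute. By resolution of singularities and the proper mapping theorem, condition~(2) says that every holomorphic map from a compact complex manifold to $\widehat Y$ is constant. A product of two admissible manifolds is admissible: for~(1) consider slices in each direction in turn, and for~(2) consider the two projections.

\begin{theorem}
\label{criterion}
Suppose $Y$ is admissible of dimension $d>0$, and $m>d+k$. Then the smooth manifold $Y\times(\RR/\ZZ)^{2m}$ has a strongly minimal complex structure $X$.

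Moreover, if a complex Lie group acts holomorphically and freely on $\widehat Y$, commuting with $U$ and $\ZZ^b$, then it acts holomorphically and freely on $X$.
\end{theorem}

\begin{proof}
Choose $\RR$-linear maps
$$\tau:\RR^{2m}\to U,\qquad \lambda:\RR^{2m}\to\CC^m,\qquad \mu:\RR^b\to\CC^m$$
such that $\lambda$ is invertible and all the (complex) entries of their matrices are algebraically independent over $\QQ$. Let $L=\ZZ^b\times\ZZ^{2m}$, and define $\ell:L\to\CC^m$ by $\ell(a,n)=\mu(a)+\lambda(n)$. Then $L$ acts holomorphically on $\widehat Y\times\CC^m$ by
$$(a,n)\cdot(y,t,w)=\big(\tau(n)y,\ t+a,\ w+\ell(a,n)\big).$$
Since $\eta$ is $U$-invariant and $\lambda$ is invertible, the map
$$\widehat Y\times\RR^{2m}\to\widehat Y\times\CC^m,\qquad (y,t,v)\mapsto\big(\tau(v)y,\ t,\ \mu(t)+\lambda(v)\big)$$
is a diffeomorphism. It carries the action of $L$ by translations on $(t,v)$ to the action just defined. Hence
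$$X:=(\widehat Y\times\CC^m)/L$$
is a compact complex manifold of dimension $d+m$, diffeomorphic to $Y\times T$, where $T=\RR^{2m}/\ZZ^{2m}$.

The holomorphic forms $dw_1,\dots,dw_m$ descend to $X$. So does the holomorphic action of $V:=U\times\CC^m$. Let $\iota=(\tau,\lambda):\RR^{2m}\to V$. Under the above diffeomorphism, $\iota(v)$ acts on $Y\times T$ as translation by $v$ on $T$.

Algebraic independence has the following consequences.
\begin{itemize}
\item[(a)] The images under $\ell$ of any $r$ linearly independent elements of $L$ span a complex subspace of dimension $\min(r,m)$. In particular, $\ell$ is injective.
\item[(b)] The images under $\iota$ of any $r$ linearly independent elements of $\QQ^{2m}$ span a complex subspace of dimension $\min(r,k+m)$.
\end{itemize}
Indeed, in each case some maximal minor is a nonzero polynomial, with rational coefficients, in the entries of our matrices.

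Now let $S\subseteq X$ be a subvariety of least positive dimension. We must show that $S=X$. Let $f:S'\to S$ be a resolution of singularities.

\begin{claim}
\label{independent}
The forms $f^*dw_1,\dots,f^*dw_m$ are linearly independent over $\CC$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{independent}]
Lift $f$ to a holomorphic map $(\hat y,w)$ from the universal cover of $S'$ to $\widehat Y\times\CC^m$. The lift is equivariant for a homomorphism $\pi_1(S')\to L$, with image $L'$, say. The periods of $f^*dw$ form the group $\ell(L')$. If the claim fails then these periods lie in a complex hyperplane. By~(a), $L'$ then has rank $r<m$, and $\ell(L')$ is generated by $r$ vectors that are independent over $\CC$. So $w$ induces a holomorphic map
$$S'\to\CC^m/\ell(L')\cong(\CC^*)^r\times\CC^{m-r},$$
which is constant as $S'$ is compact. Hence $w$ is constant, $\ell(L')=0$, and $L'=0$. But now $\hat y$ descends to a map $S'\to\widehat Y$, which is constant by Definition~\ref{admissible}(2). So $f$ is constant, a contradiction.
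\end{proof}

\begin{claim}
\label{nocurve}
$\dim S>1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{nocurve}]
Let $(\ell_{ij})$ be the matrix of $\ell$. The de Rham class of $dw_i$ is $\sum_j\ell_{ij}e_j$, where the $e_j\in H^1(X,\ZZ)$ are given by the co-ordinates on $L$. Suppose $S'$ is a curve, and consider the integers $c_{jh}=\int_{S'}f^*(e_j\cup e_h)$. Note that $m\geq 2$. As a curve has no nonzero holomorphic $2$-forms,
$$0=\int_{S'}f^*(dw_1\wedge dw_2)=\sum_{j,h}\ell_{1j}\ell_{2h}c_{jh}.$$
By algebraic independence every $c_{jh}$ is zero. Hence
$$\int_{S'}f^*(dw_1\wedge d\overline w_1)=\sum_{j,h}\ell_{1j}\overline{\ell_{1h}}\,c_{jh}=0.$$
This forces $f^*dw_1=0$, contradicting Claim~\ref{independent}.
\end{proof}

It follows that $S'$ has no nonconstant meromorphic functions. Otherwise, a level hypersurface through a general point would map onto a subvariety of $X$ of dimension $\dim S-1>0$. So Lemma~\ref{sections} is available on $S'$. Applied to $\Omega^1_{S'}$, together with Claim~\ref{independent}, it gives $\dim S\geq m$. That is, $S$ has codimension at most $d$ in $X$.

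View $V$ as a space of holomorphic vector fields on $X$, and let $V_S$ be the complex subspace of those whose flows preserve $S$. These are just the ones tangent to $S$ at a general point. Applying Lemma~\ref{sections} to the cokernel of $T_{S'}\to f^*T_X$, which has rank at most $d$, we get
$$\dim V_S\geq k+m-d>2k.$$

\begin{claim}
\label{all}
$V_S=V$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{all}]
Let $R=\iota(\RR^{2m})$. It has real codimension $2k$ in $V$, so the complex subspace $R\cap iR$ has complex codimension at most $2k$. It therefore meets $V_S$ nontrivially, and so $V_S\cap R$ contains a complex line.

On the other hand, $V_S\cap R=\iota(\mathfrak r)$, where $\mathfrak r\subseteq\RR^{2m}$ is the Lie algebra of the stabiliser of $S$ in $T$. That stabiliser is closed, so $\mathfrak r$ has a basis in $\QQ^{2m}$. If $\dim\mathfrak r\leq k+m$, then by~(b) the real vector space $\iota(\mathfrak r)$ has a basis that is independent over $\CC$, and so contains no complex line. Hence $\dim\mathfrak r>k+m$. By~(b) again, $\iota(\mathfrak r)$ spans $V$ over $\CC$.
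\end{proof}

So the preimage of $S$ in $\widehat Y\times\CC^m$ is $V$-invariant. It is thus of the form $\widehat S\times\CC^m$, where $\widehat S\subseteq\widehat Y$ is nonempty, complex-analytic, and invariant under $U$ and $\ZZ^b$. By Definition~\ref{admissible}(1) we have $\widehat S=\widehat Y$, and hence $S=X$.

For the ``moreover'' clause, let the group act on the first factor of $\widehat Y\times\CC^m$. This action commutes with $L$ and so descends to $X$. If an element $h$ fixes the class of $(\hat y,w)$, then $(h\hat y,w)=l\cdot(\hat y,w)$ for some $l\in L$. Then $\ell(l)=0$, so $l=0$ and $h\hat y=\hat y$. Hence $h=1$.
\end{proof}

\section{A warm-up: quotients of semisimple groups}
\label{warmup}

Call a nontrivial connected complex semisimple Lie group \emph{classical} if its simple factors are of type $A$, $B$, $C$ or $D$. Fix such a group $G$, with an Iwasawa decomposition $G=KAN$. Here $K$ is a maximal compact subgroup, $A\cong\RR^r$, and $N$ is a maximal unipotent algebraic subgroup. Set
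$$W:=G/N.$$
Then $G$ acts on $W$ on the left, and $A$ acts on the right by biholomorphisms. Fix a lattice $A_0\cong\ZZ^r$ in $A$. For example, if $G=\SL_2(\CC)$ then $W=\CC^2\setminus\{0\}$ and $W/A_0$ is a Hopf surface. We need the following properties of $W$.
\begin{itemize}
\item As a smooth manifold $W=K\times A$. So $K$ acts freely, $W/A_0$ is compact, and the projection $\alpha:W\to A$ is $K$-invariant and $A$-equivariant.
\item The $K$-orbits are generic submanifolds of $W$, because $\mathfrak g=\mathfrak k+i\mathfrak k$.
\item There is an injective equivariant holomorphic map from $W$ to a finite-dimensional representation of $G$. This is by Chevalley's theorem, as $N$ has no nontrivial algebraic characters.
\end{itemize}

\begin{lemma}
\label{maximum}
Suppose $S$ is a compact complex manifold with universal cover $\widetilde S$, and $q:\widetilde S\to W$ is holomorphic and equivariant for a homomorphism $\sigma:\pi_1(S)\to K$. Then $q$ is constant and $\sigma$ is trivial.
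\end{lemma}

\begin{proof}
View $q$ as taking values in a representation of $G$, equipped with a $K$-invariant hermitian norm. Then $\|q\|^2$ descends to a plurisubharmonic function on $S$, and so is constant. From $\partial\bar\partial\|q\|^2=0$ we get $dq=0$. Now $\sigma(\pi_1(S))$ fixes a point of $W$, and $K$ acts freely.
\end{proof}

The next lemma is a form of the minimality of horospherical actions (see~\cite{veech}). We include the usual argument, due to Margulis, that derives it from mixing.

\begin{lemma}
\label{lattice}
Let $\mathcal G=G\times G\times K$. There exist a torsion-free cocompact lattice $\Delta<\mathcal G$, and a complex subgroup $U\cong\CC^k$ of the second factor, such that
\begin{itemize}
\item[(a)] each of the three projections $\delta\mapsto\delta_i$ is injective on $\Delta$, and
\item[(b)] every orbit of $U$, acting on the right, is dense in $\Delta\backslash\mathcal G$.
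\end{itemize}
\end{lemma}

\begin{proof}
The conclusion passes to products. As $\Delta$ is torsion-free, it also passes to quotients by finite central subgroups. So assume $G$ is simple and simply connected.

Let $\mathbf G$ be a $\QQ$-form of $K$. The field $F=\QQ(\sqrt[5]2)$ has two complex places and one real place, so that $\mathbf G(F\otimes\RR)=\mathcal G$. Let $\Delta$ be a torsion-free congruence subgroup of $\mathbf G(\mathcal O_F)$. Since $K$ is compact, $\mathbf G$ is anisotropic over $F$, and so $\Delta$ is a cocompact lattice~\cite[Chapter~4]{pr}. The projections are induced by embeddings of $F$, which gives~(a).

By strong approximation~\cite[Theorem~7.12]{pr}, the projection of $\Delta$ to the product of the first and third factors is dense. Hence the second factor acts ergodically on $\Xi:=\Delta\backslash\mathcal G$. By the Howe--Moore theorem~\cite{hm}, this action is mixing.

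As $G$ is classical, the second factor has a parabolic subgroup whose unipotent radical $U$ is abelian. Let $P^-$ be an opposite parabolic, and $H=G\times P^-\times K$. Then $UH$ is open in $\mathcal G$. There is a one-parameter subgroup $(a_t)$ of the second factor such that $\Ad(a_t)$ acts by $e^{-t}$, $1$ and $e^t$ on the Lie algebras of $U$, the Levi factor, and the unipotent radical of $P^-$, respectively. In particular $\Ad(a_{-t})$ is uniformly bounded on the Lie algebra of $H$ for $t\geq0$.

Let $O\subseteq\Xi$ be nonempty and open. Choose a nonempty open set $O'$, and a neighbourhood $B$ of $1$ in $H$, such that $O'a_{-t}Ba_t\subseteq O$ for all $t\geq0$. As $UB^{-1}$ is a neighbourhood of $1$ in $\mathcal G$, we can cover $\Xi$ by finitely many nonempty open sets $O_i$ such that $O_i\subseteq yUB^{-1}$ for every $y\in O_i$. By mixing, there is $t\geq0$ such that every $O_ia_t$ meets $O'$. Given $x\in\Xi$, choose $i$ with $xa_{-t}\in O_i$. Then $xa_{-t}uh^{-1}a_t\in O'$ for some $u\in U$ and $h\in B$. Multiplying on the right by $a_{-t}ha_t$, we get $x(a_{-t}ua_t)\in O$. So $xU$ meets $O$.
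\end{proof}

Let $\Delta$ act on $G\times G\times W$ by $\delta(g,g',q)=(\delta_1g,\delta_2g',\delta_3q)$, and set
$$Y_G:=\Delta\backslash\big(G\times G\times W/A_0\big).$$
This is a compact complex manifold, on which $U$ acts by right translation of $g'$. The map $\alpha(q)$ induces a $U$-invariant map $\eta:Y_G\to A/A_0$, and the associated covering is $\widehat Y_G=\Delta\backslash(G\times G\times W)$.

\begin{proposition}
\label{yg}
$Y_G$ is admissible. Right translation of the first co-ordinate is a free holomorphic action of $G$ on $\widehat Y_G$ that commutes with $U$ and $A_0$.
\end{proposition}

\begin{proof}
Take a nonempty $U$-invariant complex-analytic subset of $Y_G$, and a point $(g_0,g_0',q_0)$ in its preimage in $G\times G\times W$. The set of $(g,g',c)\in\mathcal G$ for which $(g,g',cq_0)$ lies in that preimage is nonempty, closed, and invariant under $\Delta$ and $U$. By Lemma~\ref{lattice}(b) it is all of $\mathcal G$. So the preimage contains the generic submanifold $G\times G\times Kq_0$, and is everything by Lemma~\ref{generic}.

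A holomorphic map from a compact manifold $S$ to $\widehat Y_G$ lifts to a map $(g,g',q)$ on $\widetilde S$, equivariant for some $\delta:\pi_1(S)\to\Delta$. By Lemma~\ref{maximum}, $q$ is constant and $\delta_3$ is trivial. So $\delta$ is trivial by Lemma~\ref{lattice}(a). Then $g$ and $g'$ descend to $S$, and they are constant because $G$ is affine. This proves admissibility.

Finally, if $(gh,g',q)=\delta(g,g',q)$ then $\delta_2=1$. So $\delta=1$ and $h=1$.
\end{proof}

\begin{corollary}
\label{trivial}
Suppose $Y$ is admissible (possibly a point) and $n\geq2$. For every $m$ above a bound depending only on $\dim Y$, $k$ and $n$, the manifold
$$Y\times Y_{\SL_n(\CC)}\times(\RR/\ZZ)^{2m}$$
has a complex structure that is strongly minimal, has trivial geometry, and admits a free holomorphic action of $\SL_n(\CC)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{criterion} to $Y\times Y_{\SL_n(\CC)}$, using Proposition~\ref{yg}. The resulting manifold is not a curve. It is not a torus either, since the identity component of the automorphism group of a torus is abelian. Now use Fact~\ref{trichotomy}.
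\end{proof}

\section{The general case}
\label{general}

We now construct admissible manifolds over a prescribed base $Z$. A flat bundle over $Z$ with fibre $Y_G$ will not do as it stands, since its fibres are $U$-invariant subvarieties. We will change the complex structure so that the fibres become generic real submanifolds.

\begin{definition}
Suppose $G_1$ is a classical group, $P$ is a parabolic subgroup, and $\Gamma$ is a subgroup of $G_1$. A compact complex manifold $Z$ is \emph{modelled on $G_1/P$ with holonomy $\Gamma$} if $Z=\Gamma\backslash\widetilde Z$, where $\Gamma$ acts freely, holomorphically and properly discontinuously on a connected complex manifold $\widetilde Z$, and there is a $\Gamma$-equivariant local biholomorphism $D:\widetilde Z\to G_1/P$.
\end{definition}

\begin{theorem}
\label{bundle}
Suppose $Z$ is modelled on $G_1/P$ with holonomy $\Gamma$, and there is an injective homomorphism of abstract groups $\sigma:\Gamma\to\SU(n')$, where $n'\geq2$. Then there is an admissible manifold $Y$ that is a smooth fibre bundle over $Z$. Moreover,
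\begin{itemize}
\item[(a)] $\dim Y$ and $k$ are bounded in terms of $G_1$ and $n'$, and
\item[(b)] if $j:\Sigma\to\widetilde Z$ is a continuous map from a finite complex and $D\circ j$ is null-homotopic, then the induced map $\Sigma\to Z$ lifts to $Y$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $G_2=\SL_{n'}(\CC)$ and $G=G_1\times G_2$. Embed $\Gamma$ in $G$ by $\gamma\mapsto(\gamma,\sigma(\gamma))$. Choose Iwasawa decompositions $G_i=K_iA_iN_i$ with $A_1N_1\subseteq P$ and $K_2=\SU(n')$. We use the notation of Section~\ref{warmup} for their product, so that $W=W_1\times W_2$. The natural map $p:W\to W_1\to G_1/P$ is an equivariant holomorphic fibre bundle with connected fibres, and it is $A$-invariant. Set
$$E:=\{(z,x)\in\widetilde Z\times W: D(z)=p(x)\}.$$
The groups $\Gamma$ and $A_0$ act on $E$. The second projection, written $\zeta\mapsto x(\zeta)$, is a local biholomorphism $E\to W$, equivariant for both groups.

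On the smooth manifold $\widetilde Y:=G\times G\times W\times E$ we have four commuting actions. They send $(g,g',q,\zeta)$ to
\begin{align*}
&(\delta_1g,\ \delta_2g',\ \delta_3q,\ \zeta) && \text{for }\delta\in\Delta,\\
&(g\gamma^{-1},\ g',\ q,\ \gamma\zeta) && \text{for }\gamma\in\Gamma,\\
&(g,\ g',\ qa,\ \zeta a') && \text{for }(a,a')\in A_0^2,\\
&(g,\ g'u,\ q,\ \zeta) && \text{for }u\in U.
\end{align*}
Let $Y:=\widetilde Y/(\Delta\times\Gamma\times A_0^2)$. The quotient of $\widetilde Y$ by $\Delta\times A_0^2$ is $Y_G\times E/A_0$. This is a bundle over $\widetilde Z$ with compact connected fibres, and the action of $\Gamma$ on it covers the action on $\widetilde Z$. So $\widetilde Y\to Y$ is a regular covering, and $Y$ is a compact manifold that is a smooth fibre bundle over $Z$. Part~(a) is clear. For~(b), lift the null-homotopic map $D\circ j$ through the bundle $p$. This gives a lift of $j$ to $E$, and we take $g$, $g'$ and $q$ to be constant.

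Next we define the complex structure. Let $\overline W$ denote $W$ with the conjugate complex structure, and consider the local diffeomorphism
$$\Psi:\widetilde Y\to G\times G\times W\times\overline W,\qquad \Psi(g,g',q,\zeta)=\big(g,\ g',\ q,\ g\cdot x(\zeta)\big).$$
Give $\widetilde Y$ the complex structure $J$ that makes $\Psi$ holomorphic. In terms of the co-ordinates $(g,g',q,x')$ on the target, the four actions become
$$(\delta_1g,\delta_2g',\delta_3q,\delta_1x'),\quad (g\gamma^{-1},g',q,x'),\quad (g,g',qa,x'a'),\quad (g,g'u,q,x').$$
A biholomorphism of $W$ is also one of $\overline W$. So the three discrete groups act by biholomorphisms, and $Y$ is a complex manifold with a holomorphic action of $U$.

The map $E/\Gamma\to E/(\Gamma\times A_0)$ is a principal $A_0$-bundle, and $A$ is a vector group. So a partition of unity gives a smooth map $\beta:E\to A$ that is $\Gamma$-invariant and $A_0$-equivariant. The pair $\big(\alpha(q),\beta(\zeta)\big)$ induces a $U$-invariant map $\eta:Y\to(A/A_0)^2$, whose associated covering is $\widehat Y=\widetilde Y/(\Delta\times\Gamma)$. It remains to verify the two conditions of Definition~\ref{admissible}.

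\begin{claim}
\label{cond1}
$Y$ has no nonempty proper $U$-invariant complex-analytic subset.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cond1}]
Take a nonempty $U$-invariant complex-analytic subset, and a point $(g_0,g_0',q_0,\zeta_0)$ of its preimage in $\widetilde Y$. By Lemma~\ref{lattice}(b), exactly as in Proposition~\ref{yg}, this preimage contains
$$C:=G\times G\times Kq_0\times\{\zeta_0\}.$$
By Lemma~\ref{generic} it suffices to show that $C$ is generic at $(1,1,q_0,\zeta_0)$. Write $x_0=x(\zeta_0)$. Under $\Psi$, the tangent space to $C$ at this point is
$$\mathcal T=\{(\xi,\ \xi',\ \kappa q_0,\ \xi x_0):\xi,\xi'\in\mathfrak g,\ \kappa\in\mathfrak k\}.$$
Because the last factor carries the conjugate structure,
$$J(\xi,0,0,\xi x_0)=\big(i\xi,0,0,-(i\xi)x_0\big).$$
But $\big(i\xi,0,0,(i\xi)x_0\big)\in\mathcal T$. Hence $\mathcal T+J\mathcal T$ contains $(0,0,0,\xi x_0)$ for every $\xi\in\mathfrak g$. As $G$ is transitive on $W$, it contains the whole tangent space of the last factor. It then contains that of the first factor too. It contains that of the second by inspection, and that of the third because $Kq_0$ is generic in $W$.
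\end{proof}

\begin{claim}
\label{cond2}
Every holomorphic map from a compact complex manifold $S$ to $\widehat Y$ is constant.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cond2}]
Lift the map to $(g,g',q,\zeta):\widetilde S\to\widetilde Y$, equivariant for a homomorphism $(\delta,\gamma):\pi_1(S)\to\Delta\times\Gamma$. Then $g$, $g'$ and $q$ are holomorphic, while $x'=g\cdot x(\zeta)$ is an antiholomorphic map to $W$.

By Lemma~\ref{maximum}, $q$ is constant and $\delta_3$ is trivial. Hence $\delta$ is trivial. So $g'$ and $x'$ descend to $S$. They are constant, as $G$ and $W$ inject holomorphically into vector spaces.

It follows that $x(\zeta)=g^{-1}x'$ is a \emph{holomorphic} map $\widetilde S\to W$. Its component in $W_2$ is equivariant for $\sigma\circ\gamma:\pi_1(S)\to K_2$. By Lemma~\ref{maximum} applied to $G_2$, the homomorphism $\sigma\circ\gamma$ is trivial. As $\sigma$ is injective, $\gamma$ is trivial. So $g$ also descends to $S$ and is constant.

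All four components of $\Psi(g,g',q,\zeta)$ are thus constant, and $\Psi$ is a local diffeomorphism.
\end{proof}

This completes the proof of Theorem~\ref{bundle}.
\end{proof}

Together with Corollary~\ref{trivial}, this shows that every $Z$ as in the theorem is the base of a smooth fibre bundle whose total space is strongly minimal with trivial geometry.

\section{Prescribing a retract}
\label{retracts}

It remains to find a suitable $Z$. We view $S^s$ as the unit sphere in $\RR^{s+1}$, and as the boundary of the ball model of hyperbolic space $\HH^{s+1}$, with centre $o$. The identity component $\SO_0(s+1,1)$ acts on both.

\begin{proposition}
\label{conformal}
Suppose $s\geq2$, and $\Sigma\subset S^s$ is homeomorphic to a finite connected simplicial complex. Then there exist a subgroup $\Gamma<\SO_0(s+1,1)$ and a connected $\Gamma$-invariant open set $\Omega\subseteq S^s$ containing $\Sigma$, such that
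\begin{itemize}
\item[(a)] $\Gamma$ acts freely, properly discontinuously and cocompactly on $\Omega$,
\item[(b)] $\Gamma$ embeds as an abstract group in $\SO(s+2)$, and
\item[(c)] the map $\Sigma\to\Gamma\backslash\Omega$ has a left homotopy inverse.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal O=\ZZ[\sqrt2]$, and realise $\HH^{s+1}$ using the form
$$\langle v,v\rangle=-\sqrt2\,x_0^2+x_1^2+\dots+x_{s+1}^2,\qquad v=(x_0,\dots,x_{s+1}),$$
with $o$ on the $x_0$-axis. The Galois conjugate form is positive definite. So the matrices in $\SO_0(s+1,1)$ with entries in $\mathcal O$ form a cocompact lattice $\Lambda$, and Galois conjugation embeds $\Lambda$ in a copy of $\SO(s+2)$. For an odd prime $p$, the principal congruence subgroup $\Lambda(p)$ is torsion-free.

A vector $v$ with $\langle v,v\rangle>0$ determines a hyperplane $H_v\subset\HH^{s+1}$, namely the one orthogonal to $v$. If $o\notin H_v$, let $B_v\subset S^s$ be the open round ball bounded by $\partial H_v$ on the side away from $o$. It is smaller than a hemisphere, and its radius decreases to $0$ as the distance $d(o,H_v)$ increases to infinity. Recall that the spheres $\partial H_v$ and $\partial H_{v'}$ meet if and only if
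\begin{equation}
\label{meet}
\langle v,v'\rangle^2\leq\langle v,v\rangle\langle v',v'\rangle.
\end{equation}

Choose $\epsilon>0$ such that the open $3\epsilon$-neighbourhood of $\Sigma$ in $\RR^{s+1}$ has a retraction $\rho$ onto $\Sigma$. Since $\QQ(\sqrt2)$ is dense in $\RR$, we can cover $\Sigma$ by finitely many balls $B_{v_1},\dots,B_{v_h}$ of Euclidean diameter less than $\epsilon$, with $v_j\in\mathcal O^{s+2}$. Take the cover to be minimal. Then none of the balls contains another, and we can pick points $c_j\in B_{v_j}\cap\Sigma$. Let $\mathcal V_j=\Lambda(p)v_j$ and $\mathcal V=\bigcup_j\mathcal V_j$.

\begin{claim}
\label{congruence}
The hyperplanes $H_v$, for $v\in\mathcal V$, form a locally finite family. For $p$ sufficiently large, the following also hold.
\begin{itemize}
\item[(i)] If $v\in\mathcal V_j\setminus\{v_j\}$, then $d(o,H_v)>\max_i d(o,H_{v_i})$.
\item[(ii)] If $v\in\mathcal V_i$, $v'\in\mathcal V_j$, and $\partial H_v$ meets $\partial H_{v'}$, then $\partial H_{v_i}$ meets $\partial H_{v_j}$.
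\end{itemize}
\end{claim}

\begin{proof}[Proof of Claim~\ref{congruence}]
Consider the vectors $v\in\mathcal O^{s+2}$ with a given positive value of $\langle v,v\rangle$ and with $d(o,H_v)$ below a given bound. Their co-ordinates are bounded. The conjugates of their co-ordinates are bounded too, by definiteness of the conjugate form. So there are only finitely many such vectors. This gives local finiteness. It also gives~(i), since for large $p$ none of the finitely many relevant vectors other than $v_j$ is congruent to $v_j$ modulo $p$.

In~(ii), $\langle v,v'\rangle$ is bounded independently of $p$ by~(\ref{meet}). Its conjugate is bounded independently of $p$ by the Cauchy--Schwarz inequality. But $\langle v,v'\rangle-\langle v_i,v_j\rangle$ lies in $p\mathcal O$, whose nonzero elements have norm at least $p^2$ in absolute value. So for large $p$ we have $\langle v,v'\rangle=\langle v_i,v_j\rangle$. Hence $v_i$ and $v_j$ satisfy~(\ref{meet}).
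\end{proof}

Fix such a $p$. By~(i), $o$ lies on none of the hyperplanes $H_v$ with $v\in\mathcal V$. These hyperplanes cut $\HH^{s+1}$ into closed convex chambers, which $\Lambda(p)$ permutes. Let $C$ be the chamber containing $o$, and let $\Gamma$ be its stabiliser in $\Lambda(p)$. Part~(b) holds because $\Gamma\leq\Lambda$.

The group $\Gamma$ acts cocompactly on $C$. Indeed, take a compact set $C'$ whose $\Lambda(p)$-translates cover $\HH^{s+1}$. Only finitely many chambers of the form $\gamma^{-1}C$ meet $C'$, say those given by $\gamma_1,\dots,\gamma_e\in\Lambda(p)$. Then the $\Gamma$-translates of $\bigcup_i(C\cap\gamma_iC')$ cover $C$.

Let $\Omega$ be the complement in $S^s$ of the ideal boundary of $C$. Considering rays from $o$, we see that
$$\Omega=\bigcup_{v\in\mathcal V}B_v\supseteq\Sigma.$$
The nearest point retraction onto a closed convex set extends continuously to the closed ball, and fixes the ideal boundary of that set~\cite[Chapter~1]{em}. It therefore restricts to a proper $\Gamma$-equivariant map $\Omega\to C$. As $\Gamma$ is discrete, torsion-free and cocompact on $C$, part~(a) follows.

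We turn to~(c). Since $\Gamma$ preserves $C$, it permutes the balls $B_v$ with $v\in\mathcal V_j$, for each $j$. Call $B_v$ \emph{maximal} if it is maximal under inclusion among the balls indexed by $\mathcal V$. Only finitely many of these balls exceed any given radius, so each one lies in a maximal one. By~(i) and the minimality of the cover, each $B_{v_j}$ is maximal. Let $O_j$ be the union of the maximal balls $B_v$ with $v\in\mathcal V_j$. Then $O_1,\dots,O_h$ are $\Gamma$-invariant open sets covering $\Omega$, and $B_{v_j}\subseteq O_j$.

Two distinct maximal balls are not nested, and they cannot together cover $S^s$. So if two maximal balls meet, then their boundary spheres meet. By~(ii), it follows that
$$O_i\cap O_j\neq\emptyset\quad\Longrightarrow\quad |c_i-c_j|\leq2\epsilon.$$
Take a partition of unity $(\chi_j)$ on $\Gamma\backslash\Omega$ subordinate to the sets $\Gamma\backslash O_j$, and define
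$$\phi=\sum_j\chi_jc_j:\Gamma\backslash\Omega\to\RR^{s+1}.$$
On $\Gamma\backslash O_j$ we have $|\phi-c_j|\leq2\epsilon$. Hence $\rho\circ\phi:\Gamma\backslash\Omega\to\Sigma$ is defined. If $x\in\Sigma$ then $x\in B_{v_j}\subseteq O_j$ for some $j$, and so $|\phi(\Gamma x)-x|<3\epsilon$. Applying $\rho$ to the straight line homotopy shows that $\rho\circ\phi$ is a left homotopy inverse to $\Sigma\to\Gamma\backslash\Omega$.

Finally, replace $\Omega$ by its component containing $\Sigma$, and $\Gamma$ by the stabiliser of that component. This replaces $\Gamma\backslash\Omega$ by one of its components, and preserves (a), (b) and~(c).
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{main}
Suppose $\Sigma$ is a finite connected simplicial complex and $n\geq2$. Then there is a compact complex manifold $X$ such that
\begin{itemize}
\item[(i)] $X$ is strongly minimal and has trivial geometry,
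\item[(ii)] $\Sigma$ is homeomorphic to a retract of $X$, and
\item[(iii)] $\SL_n(\CC)$ acts holomorphically and freely on $X$.
\end{itemize}
The dimension of $X$ can be taken to be any integer above a bound depending only on $\dim\Sigma$ and $n$.
\end{theorem}

\begin{proof}
Let $s=2\dim\Sigma+4$, and embed $\Sigma$ in $\RR^s=S^s\setminus\{\infty\}$. Let $\Gamma$ and $\Omega$ be given by Proposition~\ref{conformal}.

We recall the twistor fibration of $S^s$. Let $G_1\cong\SO(s+2,\CC)$ be the complexification of $\SO_0(s+1,1)$. Let $G_1/P$ be one of the two connected families of maximal isotropic subspaces $\Pi\subset\CC^{s+2}$; these have dimension $s/2+1$. The real points of $\Pi$ form an isotropic subspace of $\RR^{s+1,1}$, so of dimension at most one. That subspace is nonzero, for otherwise $\CC^{s+2}=\Pi\oplus\overline\Pi$ would give $\RR^{s+1,1}$ an orthogonal complex structure, which its signature forbids. Sending $\Pi$ to this null line defines a smooth $\SO_0(s+1,1)$-equivariant map
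$$\theta:G_1/P\to S^s.$$
As $S^s$ is homogeneous, $\theta$ is a fibre bundle. Its fibres are compact, and they are connected because $S^s$ is simply connected.

Let $\widetilde Z=\theta^{-1}(\Omega)$ and $Z=\Gamma\backslash\widetilde Z$. Then $Z$ is a compact complex manifold that fibres over $\Gamma\backslash\Omega$. It is modelled on $G_1/P$ with holonomy $\Gamma$, the map $D$ being the inclusion. Also, $\Gamma$ embeds in $\SO(s+2)<\SU(s+2)$. So Theorem~\ref{bundle} gives an admissible $Y$ that fibres over $Z$, with $\dim Y$ and $k$ bounded in terms of $s$. Corollary~\ref{trivial} then gives a manifold $X$ of any sufficiently large dimension that satisfies (i) and~(iii), and is diffeomorphic to the product of $Y$ with another manifold.

The bundle $\theta$ has a section over the contractible set $\RR^s$. Its restriction to $\Sigma$ is a map $j:\Sigma\to\widetilde Z$ that is null-homotopic in $G_1/P$. By Theorem~\ref{bundle}(b), the map $\Sigma\to\Gamma\backslash\Omega$ therefore lifts through
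$$X\to Y\to Z\to\Gamma\backslash\Omega$$
to a map $f:\Sigma\to X$. By Proposition~\ref{conformal}(c), $f$ has a left homotopy inverse. Since $\dim_\RR X>2\dim\Sigma$, we may deform $f$ to a piecewise linear embedding for a triangulation of $X$. By the homotopy extension property, the left homotopy inverse can then be deformed to a retraction. This proves~(ii).
\end{proof}

\begin{corollary}
In every sufficiently large dimension $d$, the following hold.
\begin{itemize}
\item[(a)] Every finitely presented group is a retract of the fundamental group of a trivial strongly minimal compact complex manifold of dimension $d$.
\item[(b)] There is a trivial strongly minimal compact complex manifold of dimension $d$ whose fundamental group contains every finitely presented group. In particular, this group is not residually finite and has unsolvable word problem.
\end{itemize}
\end{corollary}

\begin{proof}
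For~(a), apply Theorem~\ref{main} with $n=2$ to a $2$-complex with the given fundamental group. For~(b), apply~(a) to Higman's finitely presented group containing all finitely presented groups~\cite{higman}.
\end{proof}

We close by indicating what the method leaves open. The fundamental groups of our manifolds are always larger than the prescribed retract, and we do not know which groups occur exactly. Also, every manifold produced by Theorem~\ref{criterion} has nonzero holomorphic vector fields, and hence uncountably many correspondences. By~\cite[Proposition~3.6]{mp}, the manifolds of Theorem~\ref{main} therefore have no full countable language, and in particular are not essentially $\aleph_0$-categorical. Our results thus show that triviality alone allows arbitrary retracts, but they do not rule out a classification in the $\aleph_0$-categorical case. It would be interesting to know whether an essentially $\aleph_0$-categorical strongly minimal manifold must have finite fundamental group.

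\end{document}
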